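\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\bB}{\mathbf B}
\newcommand{\sF}{\mathsf F}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{A geometric formula for weighted orbital integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}
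\subjclass[2020]{11F72, 22E30}

\begin{abstract}
We extend the geometric formula of Bismut and Shen for semisimple orbital integrals to Arthur's weighted orbital integrals. The result holds for every connected real reductive group, every Levi subgroup and every homogeneous vector bundle, and for functions of the whole center of the enveloping algebra. The weighted orbital integral is expressed by Euclidean integrals against explicit piecewise elementary functions.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Bismut \cite{B} evaluated the semisimple orbital integrals of the heat kernel of a symmetric space as Euclidean integrals of elementary functions. Bismut and Shen \cite{BS} showed how to insert an element of the center of the enveloping algebra in this formula. These integrals are the geometric terms of the trace formula for a compact quotient. For a noncompact quotient, they are joined by Arthur's weighted orbital integrals. Here we obtain a formula of the same kind for the weighted integrals, in any rank.

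We first fix the notation. Let $G$ be a connected real reductive group in Harish-Chandra's class, with Cartan involution $\theta$, maximal compact subgroup $K$, and Lie algebra $\fg=\fp\oplus\fk$. An invariant form $B$, positive on $\fp$ and negative on $\fk$, defines the metric of $X=G/K$, whose base point is $x_0$. We fix a finite-dimensional unitary representation $\rho^E$ of $K$, and put $F=G\times_KE$.

Let $\fh=\fa\oplus\ft$, with $\fa\subset\fp$ and $\ft\subset\fk$, be a Cartan subalgebra. We denote by $H$ its centralizer, by $\Sigma$ its root system, by $\xi_\alpha$ the root characters of $H$, and by $W$ the algebraic Weyl group. The space $\fh_i=\fa\oplus i\ft$ is Euclidean. Let $\mathcal G$ be the space of smooth functions on $\fh_i$ for which all the norms
\[
\|\varphi\|_N=\max_{|\mu|\le N}\sup_h e^{N|h|}|\partial^\mu\varphi(h)|
\]
are finite. For $\varphi\in\mathcal G^W$, let $Q_\varphi$ be the operator on $L^2(X,F)$ which is the function $\int_{\fh_i}\varphi(h)e^{-\lambda(h)}dh$ of the infinitesimal character $\lambda$. The operators $z\mu(\sqrt{C^{\fg,X}+A})$ of \cite{BS}, where $z\in Z(\fg)$ and $C^{\fg,X}$ is the Casimir, are of this form. The heat operator corresponds to a Gaussian $\varphi$. Put $f_\varphi(g)=\Tr[g_*Q_\varphi(g^{-1}x_0,x_0)]$.

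Let $M$ be a $\theta$-stable Levi subgroup with split component $\fa_M$. Let $\fa_M^G$ be the orthogonal of $\fa_G$ in $\fa_M$, and let $v_M$ be Arthur's weight. Let $\gamma\in M$ be semisimple, and assume that its connected centralizer $Z^0(\gamma)$ lies in $M$. The weighted orbital integral is then given by
\begin{equation}\label{eq:woi}
\Tr_M^{[\gamma]}[Q_\varphi]=\int_{Z^0(\gamma)\backslash G}f_\varphi(x^{-1}\gamma x)\,v_M(x)\,dx .
\end{equation}
Haar measures are normalized as in \cite{BS}: symmetric spaces carry their Riemannian volume, and maximal compact subgroups have mass $1$. Since $v_G=1$, the case $M=G$ is the ordinary orbital integral.

After conjugation in $M$, we have $\gamma=ke^a$ with $k\in K$, $a\in\fp$, $\Ad(k)a=a$. Let $\fz(\gamma)=\fp(\gamma)\oplus\fk(\gamma)$ be the Lie algebra of $Z^0(\gamma)$. Put $K^0(\gamma)=K\cap Z^0(\gamma)$ and
\[
D(\gamma)=\bigl|\det(1-\Ad(\gamma))|_{\fg/\fz(\gamma)}\bigr|^{1/2}.
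\]

Let $\mathcal V$ be the finite set of subspaces of $\fa$ that are spanned by projections of roots. For $V\in\mathcal V$, put $\fh_V=i\ft\oplus V$. Let $d(V,M)\ge0$ be the Jacobian of the orthogonal projection $V\to\fa_M^G$ if the dimensions agree, and $0$ otherwise.

We call $\gamma=ke^a\in H$ \emph{generic} if it is regular and if $\xi_\alpha(k)\neq1$ for every nonreal root $\alpha$. For generic $\gamma$ and a positive system $b\subset\Sigma$, Definition \ref{def:J} gives a function $\cJ_V(\gamma,b,\cdot)$ on $\fh_V$. For $V=0$, it is the integrand of Bismut's formula. In general it is obtained from that integrand in $\dim V$ steps, each of which is a finite sum. On each cell of a finite polyhedral decomposition of $\fh_V$, it is a rational function of exponentials of linear forms.

Here is our main result.

\begin{theorem}\label{thm:main}
Let $\gamma=ke^a\in M$ be semisimple with $Z^0(\gamma)\subset M$. Let $\fh$ be a fundamental $\theta$-stable Cartan subalgebra of $\fz(\gamma)$, and let $\varphi\in\mathcal G^W$.

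\textup{(1)} If $\gamma$ is generic, then $\cJ_V(\gamma,b,y)=O(e^{N|y|})$ for some $N$, and for any $b$,
\begin{equation}\label{eq:main1}
D(\gamma)\Tr_M^{[\gamma]}[Q_\varphi]=\sum_{V\in\mathcal V}d(V,M)\int_{\fh_V}\varphi(y-a)\,\cJ_V(\gamma,b,y)\,dy .
\end{equation}

\textup{(2)} In general, choose $b$ among the positive systems that consist of roots of a parabolic subgroup with Levi factor $M$. Choose $Y_0\in\ft$ on which no nonreal root vanishes. Let $\pi_\gamma$ be the product of the $\alpha\in b$ with $\xi_\alpha(\gamma)=1$. Then
\begin{multline}\label{eq:main2}
D(\gamma)\Tr_M^{[\gamma]}[Q_\varphi]\\
=\kappa_\gamma\lim_{\epsilon\to0^+}\sum_{V\in\mathcal V}d(V,M)\int_{\fh_V}\bigl(\pi_\gamma(-\partial)\varphi\bigr)(y-a)\,\cJ_V(\gamma e^{\epsilon Y_0},b,y)\,dy,
\end{multline}
where
\[
\kappa_\gamma=(-1)^{(\dim\fp(\gamma)-\dim\fa)/2}\,\frac{\pi_\gamma(Y_0)}{|\pi_\gamma(Y_0)|}\,\frac{\mathrm{Vol}(K^0(\gamma)/\exp\ft)}{(2\pi)^{\deg\pi_\gamma}|W(\ft:\fk(\gamma))|},
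\]
and the last volume is the Riemannian one for $-B$.
\end{theorem}

When $M=G$, only $V=0$ contributes. For $Q_\varphi=z\mu(\sqrt{C^{\fg,X}+A})$, the limit in \eqref{eq:main2} is then the one computed in \cite[Section 8]{BS}, and we get back \cite[Theorem 1.1]{BS}. The regular case of that theorem is the starting point of our induction.

If $Z^0(\gamma)\not\subset M$, the integral \eqref{eq:woi} is not defined. Arthur \cite{A88} replaces it by a limit of linear combinations of the integrals evaluated here. We do not put this further limit in closed form, and we do not treat nonsemisimple $\gamma$.

Bismut's formula was extended to twisted orbital integrals by Liu \cite{L}, and was related to representation theory by Shen, Song and Tang \cite{SST}. These works do not involve weights. Weighted orbital integrals on real groups have mostly been studied through their Fourier transforms. These were computed for $\mathrm{SL}_2(\R)$ by Arthur, Herb and Sally \cite{AHS}, and in real rank one by Hoffmann \cite{H97}. Partial results in higher rank are in \cite{H08}.

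The differential equations and jump conditions for weighted orbital integrals are due to Arthur \cite{A76,A88}. We rederive them in the precise form that we need. The idea of combining multipliers with the limit $a\to\infty$ comes from \cite{A06}. The passage to a first order system is modeled on the work of Cherednik \cite{C} and Matsuo \cite{M}.

The proof has three steps. First, we show that Arthur's differential equations come from Cherednik operators with nilpotent coupling constants. This yields a first order system in $\gamma$ for a distribution on $\fh_i$ that represents \eqref{eq:woi}. Next, we compute the jump of this distribution across the walls of real roots. Finally, we integrate the system along a ray. The individual terms obtained in this way have nonintegrable poles. The main point is to prove that these poles cancel, and that they leave no singular distribution behind.

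Section \ref{sec:woi} contains the preliminaries, and Section \ref{sec:J} the definition of $\cJ_V$. The three steps occupy Sections \ref{sec:cher}, \ref{sec:wall} and \ref{sec:gen}. In Section \ref{sec:fin} we pass to arbitrary semisimple elements, and in Section \ref{sec:ex} we work out two examples.

\section{Weighted orbital integrals and functions of the center}\label{sec:woi}

In this section we review the weights and the operators $Q_\varphi$, and then restate the formula of \cite{BS} for regular elements. Until Section \ref{sec:fin}, $\fh$ is any $\theta$-stable Cartan subalgebra.

\subsection{Roots and Levi subgroups}
We identify $\fh_i$ with its dual, and put $\alpha^\vee=2\alpha/|\alpha|^2$. A root is real if it vanishes on $\ft$, in which case $\xi_\alpha=\pm1$ on $H\cap K$. It is imaginary if it vanishes on $\fa$. Put $c_\alpha=(\xi_\alpha-1)^{-1}$, so that
\[
c_\alpha+c_{-\alpha}=-1,\qquad \partial_\nu c_\alpha=\alpha(\nu)c_\alpha c_{-\alpha}\quad(\nu\in\fh_\C).
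\]
An element $q$ of the symmetric algebra $S=S(\fh_\C)$ acts on functions on $H$ as $q(\partial)$. We let it act on functions on $\fh_i$ by $q\cdot\psi=q(-\partial)\psi$. The ball of radius $R$ in $\fh_i$ is $\bB_R$.

If $M\supset H$ is a Levi subgroup, let $\Sigma_M$ be its root system, let $r(M)=\dim\fa_M^G$, and let $y\mapsto y_M$ be the projection on $\fa_M$. For $\alpha\notin\Sigma_M$, let $M_\alpha$ be the Levi subgroup with split component $\fa_M\cap\ker\alpha$.

Let $\mathcal E$ be the space of complex vectors $u=(u_M)_{M\supset H}$. We define $g_\alpha\in\mathrm{End}(\mathcal E)$ by
\[
(g_\alpha u)_M=|\alpha_M^\vee|\,u_{M_\alpha}\ \text{ if }\alpha\notin\Sigma_M,\qquad (g_\alpha u)_M=0\ \text{ if }\alpha\in\Sigma_M .
\]
If $\fa_{M'}=\fa_M\cap\ker\alpha\cap\ker\beta$, then
\begin{equation}\label{eq:gg}
(g_\alpha g_\beta u)_M=|\alpha^\vee_M\wedge\beta^\vee_M|\,u_{M'} .
\end{equation}
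So the $g_\alpha$ commute, $g_\alpha^2=0$, and $g_\beta g_{s_\beta\alpha}=g_\beta g_\alpha$.

\subsection{The weights}
We use the following facts from \cite{A76} and \cite[Section 17]{A05}. Let $P$ run over the parabolic subgroups with Levi factor $M$, and let $H_P:G/K\to\fa_M$ be the Iwasawa projection. The points $-H_P(x)$ form a positive orthogonal set, and $v_M(x)$ is the $r(M)$-dimensional volume of their convex hull. This hull projects onto the one attached to $M_\alpha$. The function $v_M$ is left $M$-invariant and has polynomial growth. If $M\ne G$, it vanishes on $MK$.

For any positive orthogonal set $(Y_P)$, the volume is given by the polynomial
\begin{equation}\label{eq:vol}
\mathrm{vol}(Y)=\sum_P\frac{\Lambda(Y_P)^{r}}{r!\,\theta_P(\Lambda)},\qquad r=r(M).
\end{equation}
Here $\Lambda\in\fa_M^*$ is generic, and $\theta_P$ is the normalized product of the simple coroots of $P$.

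For $\alpha\notin\Sigma_M$, put $\epsilon_P=\pm1$ according as $\pm\alpha$ is a root of $P$. Adding a segment to the convex hull gives
\begin{equation}\label{eq:seg}
\mathrm{vol}\bigl((-H_P(x)+l\epsilon_P\alpha_M^\vee/2)_P\bigr)=v_M(x)+l|\alpha_M^\vee|v_{M_\alpha}(x)
\end{equation}
for $l\ge0$. As an identity of polynomials, this holds for every $l\in\R$.

For $Y\in\fg$, let $Y^\sharp$ be the derivative along $x\mapsto e^{tY}x$, extended linearly to $\fg_\C$. Choose root vectors with $B(e_\alpha,e_{-\alpha})=1$, and put $\Box_\alpha=e_\alpha^\sharp e_{-\alpha}^\sharp+e_{-\alpha}^\sharp e_\alpha^\sharp$.

\begin{proposition}\label{prop:box}
The function $v=(v_M):G\to\mathcal E$ satisfies $\Box_\alpha v=|\alpha|^2g_\alpha v$.
\end{proposition}
\begin{proof}
If $\alpha\in\Sigma_M$, both $M$-components vanish. Otherwise, $e^{-\Lambda(H_P)}$ is a weight vector killed by $e^\sharp_{\epsilon_P\alpha}$. So $\Box_\alpha$ multiplies it by $|\alpha|^2\epsilon_P\Lambda(\alpha^\vee_M)/2$. Take the terms of degree $r$ in $\Lambda$, and compare with the derivative of \eqref{eq:seg} in $l$.
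\end{proof}

\subsection{The operators $Q_\varphi$}
By the Plancherel theorem, only finitely many series of tempered representations occur in $L^2(X,F)$. Their infinitesimal characters therefore have bounded real part on $\fh_i$, and $Q_\varphi$ is well defined.

\begin{proposition}\label{prop:Q}
The map $\varphi\in\mathcal G^W\mapsto f_\varphi\in C^\infty(G)$ is continuous. If $\varphi$ is supported in $\bB_R$, then $f_\varphi(g)=0$ for $d(x_0,gx_0)>R$. If $z\in Z(\fg_\C)$ has Harish-Chandra image $p\in S^W$, then $zf_\varphi=f_{p\cdot\varphi}$. Finally, \eqref{eq:woi} converges, and is bounded by $C\|\varphi\|_N$ for some $C,N$.
\end{proposition}
\begin{proof}
For each $m$, the norm of $(C^{\fg,X})^mQ_\varphi$ is bounded by a multiple of some $\|\varphi\|_N$. Elliptic regularity gives the first statement.

Arthur's multiplier theorem \cite[Theorem III.4.2]{A83}, \cite[Section 20]{A05} (see also \cite{D}) says the following. A multiplier supported in $\bB_R$ preserves the $K$-finite functions in $C_c^\infty(G)$, and increases the radius of their support by at most $R$. We apply it to sections supported near $x_0$, and obtain the second statement.

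We have $zQ_\varphi=Q_{p(\partial)\varphi}$, and the inversion of $G$ changes $p(\lambda)$ into $p(-\lambda)$. This gives the third statement.

A radial partition of unity now shows that $|f_\varphi(g)|\le C\|\varphi\|_Ne^{-(N-N_0)d(x_0,gx_0)}$ for a fixed $N_0$ and all $N>N_0$. The displacement $d(x,\gamma x)$ grows linearly with the distance from $x$ to $Z^0(\gamma)x_0$ \cite[Theorem 3.4.1]{B}, while volumes grow at most exponentially. The last statement follows.
\end{proof}

For $\gamma\in H^{\mathrm{reg}}$, we put $u_M(\gamma,\varphi)=D(\gamma)\Tr_M^{[\gamma]}[Q_\varphi]$ and $u=(u_M)\in\mathcal E$.

\subsection{The case where $M=G$}
Let $\mathfrak i_\fk$ and $\mathfrak i_\fp$ be the sums of the compact and of the noncompact imaginary root spaces. For $\gamma=ke^a\in H^{\mathrm{reg}}$ and $Y\in i\ft$, put
\begin{equation}\label{eq:J0}
\cJ_0(k,Y)=\left[\frac{\det(1-\Ad(ke^Y))|_{\mathfrak i_\fk}}{\det(1-\Ad(ke^Y))|_{\mathfrak i_\fp}}\right]^{1/2}\Tr^E[\rho^E(ke^Y)].
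\end{equation}
The square root is continuous in $Y$ and positive at $Y=0$. Up to a power of $i$, it is a quotient of products of the $(\xi_\alpha^{1/2}-\xi_\alpha^{-1/2})(ke^Y)$. In particular $\cJ_0$ is locally a holomorphic function of $ke^Y$.

\begin{proposition}\label{prop:base}
If $\varphi\in C_c^\infty(\fh_i)^W$, then $u_G(\gamma,\varphi)=\int_{i\ft}\varphi(Y-a)\cJ_0(k,Y)dY$.
\end{proposition}
\begin{proof}
When $\varphi=p\cdot\varphi_0$, with $p\in S^W$ and $\varphi_0$ radial, this is \cite[Theorems 5.4 and 7.2]{BS}; our $k$ is their $k^{-1}$. The product of a polynomial and a radial test function is a sum of derivatives of radial test functions. Averaging over $W$, we see that the $p\cdot\varphi_0$ span a dense subspace.
\end{proof}

\section{The functions $\cJ_V$}\label{sec:J}

We now define the functions in Theorem \ref{thm:main}. We begin with the walls and the Cayley transforms attached to them.

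\subsection{Walls and Cayley transforms}
Let $\gamma=ke^a\in H$ be generic; we also call $k$ generic. Let $\delta(k)>0$ be the minimum of $1$ and of the $|\xi_\alpha(k)-1|$ for nonreal $\alpha$. Let $\Sigma(k)$ be the set of real roots $\beta$ with $\xi_\beta(k)=1$. The \emph{walls} are the hyperplanes $\fa\cap\ker\beta$, $\beta\in\Sigma(k)$. So $ke^{a'}$ is generic exactly when $a'$ lies on no wall. A point of a wall is \emph{simple} if it lies on no other wall.

For $\beta\in\Sigma(k)$, take a real root vector $e$ with $[e,-\theta e]=\beta^\vee$, and put $Z=e+\theta e\in\fk$. We use the same $Z$ for $\beta$ and $-\beta$. Then $\fh^\beta=(\fh\cap\ker\beta)\oplus\R Z$ is a $\theta$-stable Cartan subalgebra, and its Cartan subgroup $H^\beta$ contains $k$. The Cayley transform $\mathbf c_\beta:\fh_i\to\fh_i^\beta$ is the identity on $\ker\beta$ and sends $\beta^\vee$ to $-iZ$. Thus $\mathbf c_{-\beta}=\mathbf c_\beta s_\beta$.

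There is $c>0$ such that, in $H^\beta$,
\begin{equation}\label{eq:delta}
\delta(ke^{\vartheta Z/2})\ge c|\vartheta|\qquad\text{for }|\vartheta|\le c\,\delta(k).
\end{equation}
Indeed, a nonreal root of $\fh^\beta$ comes either from a nonreal root of $\fh$, or from a real root not orthogonal to $\beta$.

\subsection{The recursion}
A vector $\nu\in\fa$ is \emph{admissible} for $\gamma$ if only imaginary roots vanish on it, and if the line $a+\R\nu$ meets the walls only at simple points.

\begin{definition}\label{def:J}
We define $\cJ_V(\gamma,b,y)$ for almost every $y\in\fh_V$, by induction on $\dim V$ and for all Cartan subgroups at once. If $V=0$, it is $\cJ_0(k,y)$. Otherwise, take an admissible $\nu$, and choose its sign so that $\langle\nu,y\rangle>0$. Put $\gamma_\tau=\gamma e^{\tau\nu}$, and
\begin{multline}\label{eq:rec}
\cJ_V(\gamma,b,y)=\sum_{(\alpha,V')}\mathbf 1_{\tau>0}\,\frac{\sgn\alpha(\nu)}{\xi_\alpha(k)e^{\alpha(y+y')/2}-1}\,\cJ_{V'}(\gamma_\tau,s_\alpha b,y')\\
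+i\sum_{\beta\in\Sigma(k)\cap V}\mathbf 1_{\tau>0}\,\sgn\beta(\nu)\lim_{\vartheta\to0^+}\cJ_{V\cap\ker\beta}\bigl(\gamma_\tau e^{\vartheta Z/2},\mathbf c_\beta b,\mathbf c_\beta y\bigr).
\end{multline}
The first sum runs over the $\alpha\in b$ and $V'\in\mathcal V$ such that $\fh_V=\fh_{V'}\oplus\R\alpha^\vee$. There, $y'$ is the component of $y$ in $\fh_{V'}$, and $\tau$ is defined by $\alpha(a+\tau\nu)=\alpha(y+y')/2$. In the second sum, $\tau$ is defined by $\beta(a+\tau\nu)=0$, and the function under the limit is the one attached to $H^\beta$.
\end{definition}

We will prove in Section \ref{sec:gen} that $\cJ_V$ does not depend on the choices of $\nu$.

Let us check that the limits exist. In the first sum we may keep the same line, so that only finitely many lines occur altogether. Each $\tau$ is affine in $y$, and $\alpha(y+y')$ is a nonzero linear form on $\fh_V$. By induction, $\cJ_V$ is therefore a finite sum of terms
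\begin{equation}\label{eq:form}
m(k)\,\mathbf 1_{\mathcal C}(y)\,e^{\ell_0(y)}\prod_{j\ge1}\bigl(\xi_{\alpha_j}(k)e^{\ell_j(y)}-1\bigr)^{-1}.
\end{equation}
Here $\mathcal C$ is a polyhedron, and the $\ell_j$ are linear forms, nonzero for $j\ge1$. These data do not change when $k$ moves through generic elements. The coefficient $m(k)$ is built from matrix coefficients of $\rho^E(k)$ and from the $\xi_\alpha^{\pm1/2}(k)$ by sums and products. So the limits in \eqref{eq:rec} exist, locally uniformly outside finitely many hyperplanes, and are again sums of terms \eqref{eq:form}.

\section{Cherednik operators and the center of the enveloping algebra}\label{sec:cher}

The aim of this section is the first order system \eqref{eq:K}. We construct a commuting family of matrix Cherednik operators, show that it gives the action of $Z(\fg)$ on $u$, and then use it to define distributions on $\fh_i$.

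\subsection{Cherednik operators with nilpotent couplings}

\begin{proposition}\label{prop:cher}
There are differential operators $\cD_b(q)$ on $C^\infty(H^{\mathrm{reg}},\mathcal E)$, linear in $q\in S$, such that $\cD_b(1)=1$ and, for $\nu\in\fh_\C$,
\begin{equation}\label{eq:D}
\cD_b(\nu q)=\partial_\nu\cD_b(q)+\sum_{\alpha\in b}\alpha(\nu)c_\alpha g_\alpha\cD_{s_\alpha b}(s_\alpha q).
\end{equation}
If $p\in S^W$, then $\cD(p)=\cD_b(p)$ does not depend on $b$, and $\cD_b(qp)=\cD_b(q)\cD(p)$. If $p_2(\lambda)=\langle\lambda,\lambda\rangle$, then
\begin{equation}\label{eq:D2}
\cD(p_2)=p_2(\partial)+\sum_{\alpha\in b}|\alpha|^2c_\alpha c_{-\alpha}g_\alpha .
\end{equation}
\end{proposition}
\begin{proof}
Fix a positive system $b_0$. For $\phi:W\to C^\infty(H^{\mathrm{reg}},\mathcal E)$, put
\[
(T_\nu\phi)(w)=\partial_{w\nu}\phi(w)+\sum_{\alpha\in b_0}\alpha(\nu)c_{w\alpha}g_{w\alpha}\phi(ws_\alpha).
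\]
If $g_\alpha$ is replaced by the scalar $|\alpha^\vee|$, these are Cherednik's operators conjugated by the square root of their weight function. They commute \cite{C,O}. The quadratic terms of this commutation relation say that for each $\varrho\in W\setminus\{1\}$,
\begin{equation}\label{eq:quad}
\sum_{\alpha,\alpha'\in b_0,\ s_\alpha s_{\alpha'}=\varrho}|\alpha^\vee||\alpha'^\vee|\,c_\alpha c_{s_\alpha\alpha'}\ \alpha\wedge\alpha'=0 .
\end{equation}
The rotation $\varrho$ determines the plane of $\alpha,\alpha'$ and the oriented angle between their lines. By \eqref{eq:gg}, the operator $g_{w\alpha}g_{ws_\alpha\alpha'}/(|\alpha^\vee||\alpha'^\vee|)$ thus depends only on $(w,\varrho)$. Likewise, $\langle\alpha,\alpha'\rangle$ is the image of $\alpha\wedge\alpha'$ by a linear form depending only on $\varrho$. Also $g_\alpha^2=0$. Hence the terms quadratic in $g$ vanish in $[T_\nu,T_{\nu'}]$, and also in $\sum T_{\nu_j}^2$ for an orthonormal basis $(\nu_j)$.

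A direct computation of the linear terms now gives $[T_\nu,T_{\nu'}]=0$ and
\[
(p_2(T)\phi)(w)=p_2(\partial)\phi(w)+\sum_{\alpha\in b_0}|\alpha|^2c_\alpha c_{-\alpha}g_\alpha\phi(s_\alpha w).
\]
So $p_2(T)$ commutes with the right translations of $W$. If $\alpha$ is simple and $\alpha(\nu)=0$, then $T_\nu$ commutes with right translation by $s_\alpha$, because $s_\alpha$ permutes $b_0\setminus\{\alpha\}$. These $\nu$ and $p_2$ generate the $s_\alpha$-invariants in $S$. Therefore, for $p\in S^W$, the operator $p(T)$ preserves the functions that are constant in $w$. For such a function $\phi$, put $\cD_{wb_0}(wq)\phi=(q(T)\phi)(w)$. These operators have the stated properties.
\end{proof}

\subsection{The differential equations}
The next result is an explicit form of \cite[Proposition 11.1]{A88}.

\begin{theorem}\label{thm:rad}
If $p\in S^W$ and $\varphi\in C_c^\infty(\fh_i)^W$, then $u(\gamma,p\cdot\varphi)=\cD(p)u(\gamma,\varphi)$.
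\end{theorem}
\begin{proof}
For $U\in U(\fg_\C)$, let $\phi_U(\gamma,x)$ be obtained by applying the left-invariant operator $U$ to $f_\varphi(x^{-1}\gamma x)$ in the variable $\gamma$. Differentiate the identity $\phi_{\Ad(g)U}(g\gamma g^{-1},gx)=\phi_U(\gamma,x)$. On $H^{\mathrm{reg}}\times G$, for $Y$ in the root space of $-\alpha$, we get
\[
\phi_{YU}=-c_\alpha\bigl(\phi_{[Y,U]}+Y^\sharp\phi_U\bigr).
\]
Let $z$ be the central element with image $p$. By induction on the degree, $D\phi_z=\mathcal L(p)(D\phi_1)$, where $\mathcal L(p)$ is a polynomial in the $c_\alpha$, $\partial_\nu$ and $Y^\sharp$. Up to conjugation by $D$, it is the pullback of $z$ by the local diffeomorphism $H^{\mathrm{reg}}\times H^0\backslash G\to G$. So the $\mathcal L(p)$ commute.

Modulo $S$, the element $z$ is a sum of terms $e_{-\alpha}U$ with $\alpha\in b$. By the definition of the Harish-Chandra isomorphism, we get $\mathcal L(p)\equiv p(\partial)$ modulo the ideal generated by the $c_\alpha$, $\alpha\in b$. By \eqref{eq:D}, the same is true of $\cD(p)$. For the Casimir, the above recursion gives
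\[
\mathcal L(p_2)=p_2(\partial)+\sum_{\alpha\in b}c_\alpha c_{-\alpha}\Box_\alpha .
\]

Let $I:C_c^\infty(H^0\backslash G)\to\mathcal E$ be integration against $v$, so that $u=I(D\phi_1)$. By Proposition \ref{prop:box} and \eqref{eq:D2}, $I\mathcal L(p_2)=\cD(p_2)I$. Hence $\mathcal A=I\mathcal L(p)-\cD(p)I$ satisfies $\mathcal A\mathcal L(p_2)=\cD(p_2)\mathcal A$.

Expand $\mathcal A=\sum_{\mu\ne0}\xi_{-\mu}\mathcal A_\mu(\partial)$ as a formal series in the $\xi_{-\alpha}$, $\alpha\in b$. For a minimal $\mu$ with $\mathcal A_\mu\neq0$, we would get $(p_2(\lambda)-p_2(\lambda-\mu))\mathcal A_\mu(\lambda)=0$, which is impossible. So $\mathcal A=0$, and we conclude by Proposition \ref{prop:Q}.
\end{proof}

\subsection{A first order system}
Let $(q_j)$ be a basis of $S$ over $S^W$. By a lemma of Ra\"is \cite{R}, each $\psi\in C_c^\infty(\fh_i)$ is uniquely of the form $\sum q_j\cdot\varphi_j$, with $\varphi_j\in C_c^\infty(\fh_i)^W$. The $\varphi_j$ depend continuously on $\psi$, and they are supported in $\bB_R$ if $\psi$ is. (Their Fourier transforms are obtained by antisymmetrizing polynomial multiples of $\widehat\psi$ and dividing by the product of the positive roots.)

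\begin{definition}
For $\gamma=ke^a\in H^{\mathrm{reg}}$, let $\cU_b(\gamma)=(\cU_{M,b}(\gamma))_M$ be the $\mathcal E$-valued distribution in $h\in\fh_i$ such that
\[
\langle\cU_b(\gamma),q\cdot\varphi\rangle=\cD_b(q)u(\gamma,\varphi),\qquad q\in S,\quad\varphi\in C_c^\infty(\fh_i)^W .
\]
Let $\cK_{M,b}(\gamma)$ be the image of $\cU_{M,b}(\gamma)$ by the translation $h\mapsto y=a+h$.
\end{definition}

This is well defined by Proposition \ref{prop:cher} and Theorem \ref{thm:rad}, and it is smooth in $\gamma$. We have $d(x,\gamma x)\ge|a|$ on $X$. So Proposition \ref{prop:Q} gives
\begin{equation}\label{eq:supp}
\cK_{M,b}(\gamma)=0\quad\text{on }\{|y-a|<|a|\}.
\end{equation}
The row $G$ of $\cD_b(q)$ is $q(\partial)$. So Proposition \ref{prop:base} and the holomorphy of $\cJ_0$ give
\begin{equation}\label{eq:KG}
\cK_{G,b}(\gamma)=\cJ_0(k,Y)\,dY,\quad\text{a measure on }i\ft .
\end{equation}

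On the family $\cU=(\cU_b)$, put
\[
(\mathsf s_\alpha\cU)_b=(s_\alpha)_*\cU_{s_\alpha b},\qquad(\Omega_\nu\cU)_b=\sum_{\alpha\in b}\alpha(\nu)c_\alpha g_\alpha(\mathsf s_\alpha\cU)_b .
\]
Then \eqref{eq:D} reads
\begin{equation}\label{eq:U}
\partial_\nu^h\cU=\partial_\nu^\gamma\cU+\Omega_\nu\cU .
\end{equation}
Put $s_{\alpha,a}y=s_\alpha y+\alpha(a)\alpha^\vee$. For $\nu\in\fa$, we obtain
\begin{equation}\label{eq:K}
\partial_\nu^\gamma\cK_{M,b}=-\sum_{\alpha\in b\setminus\Sigma_M}\alpha(\nu)c_\alpha(\gamma)|\alpha_M^\vee|\,(s_{\alpha,a})_*\cK_{M_\alpha,s_\alpha b}.
\end{equation}
For $\nu\in\ft$, the same holds with $\partial_\nu^\gamma-\partial_\nu^y$ on the left. This is a Cauchy--Riemann operator in the variable $ke^Y$, where $Y$ is the component of $y$ in $i\ft$.

\section{The jump across a wall}\label{sec:wall}

In this section we compute the jump across a wall, first for $u$ and then for $\cU$.

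Let $k$ be generic, let $\beta\in\Sigma(k)$, and let $\gamma_0=ke^{a_0}$, where $a_0$ is a simple point of the wall of $\beta$. Put
\[
\eta=\beta^\vee/2,\qquad\sigma=|\eta|,\qquad s=s_\beta,\qquad\mathsf s=\mathsf s_\beta .
\]
We write $u(x),\cU(x),\cK(x)$ for the values at $\gamma_0e^{x\eta}\in H$. We write $u'(\vartheta),\cU'(\vartheta),\cK'(\vartheta)$ for the values at $\gamma_0e^{\vartheta Z/2}\in H^\beta$, transported to $\fh_i$ by $\mathbf c_\beta$. So $\vartheta$ corresponds to $x=i\vartheta$. The primed objects are indexed by the $M$ with $\beta\in\Sigma_M$. These are the only components used by $g_\beta$.

All limits in this section are locally uniform in $\gamma_0\in\{\xi_\beta=1\}$, together with their derivatives in $\gamma_0$.

\subsection{The jump of the weighted orbital integrals}
The following is the jump condition of \cite{A76}, with our normalization of measures.

\begin{proposition}\label{prop:ju}
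Let $\varphi\in C_c^\infty(\fh_i)^W$. If $\beta\in\Sigma_M$, then $u_M$ is smooth and even in $x$, $u'_M$ is smooth up to $\vartheta=\pm0$, and
\[
u'_M(+0)+u'_M(-0)=2\pi\sigma u_M(0),\qquad\partial_\vartheta u'_M(+0)+\partial_\vartheta u'_M(-0)=0 .
\]
The function $\tilde u=u+\log|x|\,g_\beta u$ is continuous at $0$, and
\[
\partial_x\tilde u(+0)-\partial_x\tilde u(-0)=-\sigma^{-1}g_\beta\partial_\vartheta u'(+0).
\]
\end{proposition}
\begin{proof}
In \eqref{eq:woi}, we first integrate over $Z^0=Z^0(\gamma_0)$. By Harish-Chandra's compactness lemma, only a compact set of $g\in Z^0\backslash G$ contributes, so we may fix $g$. The inner integrand factors through the adjoint group $\mathrm{PSL}_2(\R)$ of $Z^0$. Its hyperbolic plane carries $\sigma^2$ times the standard metric.

Let $\kappa$ run over $\exp(\R Z)$, with mass $1$. The measure on $H^0\backslash Z^0$ is $\sigma\,dl\,d\kappa$ in the coordinates $\exp(le)\kappa$, $l\in\R$. The one on $(H^\beta)^0\backslash Z^0$ is $2\pi\sigma^2\sinh l\,dl\,d\kappa$ in the coordinates $\exp(l\eta)\kappa$, $l>0$.

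For $Y=\frac t2Z+x\eta+\frac{t'}2(e-\theta e)$, the average in $\kappa$ of $f_\varphi(g^{-1}\gamma_0\kappa^{-1}e^Y\kappa g)$ is a smooth function $\Psi(t,x^2+t'^2)$. Also $D(\gamma_0e^{x\eta})/|x|$ and $D(\gamma_0e^{\vartheta Z/2})/|\vartheta|$ are smooth even functions with the same value at $0$. Up to these factors and to $v_M(g)$, if $\beta\in\Sigma_M$, the contributions of $g$ to $u_M(x)$ and to $u'_M(\vartheta)$, for $\pm\vartheta>0$, are
\[
\sigma\int_\R\Psi(t,t^2+x^2)\,dt,\qquad 2\pi\sigma^2\int_{|\vartheta|}^\infty\Psi(\pm t,t^2-\vartheta^2)\,dt .
\]
This proves the first part. The derivative of the second expression at $\vartheta=+0$ is $-2\pi\sigma^2\Psi(0,0)$.

Now let $\beta\notin\Sigma_M$. Write $\exp(le)\kappa=\bar n\exp(\lambda\beta^\vee)\bar\kappa$ in the opposite Iwasawa decomposition, so that $\lambda=\frac12\log(1+l^2)$. Then $H_P(\exp(le)\kappa g)$ equals $H_P(\kappa g)$ if $\beta$ is a root of $P$, and $\lambda\beta^\vee_M+H_P(\bar\kappa g)$ otherwise. We apply \eqref{eq:seg} with parameter $-\lambda$, use translation invariance, and split \eqref{eq:vol} according to these two cases. We get
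\[
v_M(\exp(le)\kappa g)=v_+(\kappa g)+v_-(\bar\kappa g)+\tfrac12\log(1+l^2)|\beta_M^\vee|v_{M_\beta}(g),
\]
with $v_\pm$ smooth. By the substitution $t=lx$, the term $v_+$ contributes a smooth function of $x$. So does $v_-$, as we see in the opposite coordinates. Up to $|\beta_M^\vee|v_{M_\beta}(g)$ and the smooth even factor, the rest of $\tilde u_M$ is
\[
\frac\sigma2\int_\R\Psi(t,t^2+x^2)\log(t^2+x^2)\,dt .
\]
This is continuous, and its derivative tends to $\pm\pi\sigma\Psi(0,0)$ as $x\to\pm0$.
\end{proof}

\subsection{The jump of the distributions}

\begin{theorem}\label{thm:jump}
If $\beta\in\Sigma_M$, then $\cU_M$ is smooth at $x=0$, the limits $\cU'_M(\pm0)$ exist, and
\begin{equation}\label{eq:j1}
\mathsf s\,\cU_M(0)=\cU_M(0),\qquad\cU'_M(+0)+\cU'_M(-0)=2\pi\sigma\,\cU_M(0).
\end{equation}
Moreover,
\begin{equation}\label{eq:j2}
\lim_{x\to0^+}\bigl(\cU(x)-\cU(-x)\bigr)=\frac1{2i\sigma}\,g_\beta(1-\mathsf s)\,\cU'(+0).
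\end{equation}
The same statements hold for $\cK$.
\end{theorem}
\begin{proof}
The row $M$ of $\cD_b(q)$ involves only the $c_\alpha$ with $\alpha\notin\Sigma_M$ and the components $M'\supset M$. This gives the first two assertions.

Put $\widetilde\cU=(1+\log|x|\,g_\beta\mathsf s)\cU$. We will prove \eqref{eq:j1}, the existence of $\widetilde\cU(\pm0)$, and \eqref{eq:j2} with $\widetilde\cU$ on the left. This suffices, because $g_\beta\cU$ is smooth at $0$. It also covers $\cK$, since translation by $x\eta$ makes an error $O(x\log|x|)$.

On an invariant test function $\varphi$, these claims are contained in Proposition \ref{prop:ju}.

Next we test on $\eta\cdot\varphi$, which is odd under $s$. By \eqref{eq:D},
\[
\langle\cU_b,\eta\cdot\varphi\rangle=\partial_xu+x^{-1}g_\beta u+\omega_b(x)u,\qquad
\langle\cU'_b,\eta\cdot\varphi\rangle=-i\partial_\vartheta u'+\omega_b(i\vartheta)u' .
\]
Here $\omega_b$ is a combination of the $g_\alpha$ which is holomorphic at $0$. On the components with $\beta\in\Sigma_M$, we have $g_{s\alpha}=g_\alpha$, and so $\omega_{sb}(0)=-\omega_b(0)$. This gives \eqref{eq:j1}. It also shows that the right side of \eqref{eq:j2} is $-\sigma^{-1}g_\beta\partial_\vartheta u'(+0)$. On the other hand,
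\[
\langle\widetilde\cU_b,\eta\cdot\varphi\rangle=\partial_x\tilde u+\omega_b\tilde u-\log|x|\,g_\beta\bigl(2\partial_xu+(\omega_b+\omega_{sb})u\bigr),
\]
and the last term is $O(x\log|x|)$. So the claims follow again from Proposition \ref{prop:ju}.

Now let $\beta(\nu)=0$. Then $\Omega_\nu(x)$ is smooth at $0$. We have $\mathsf s\Omega_\nu(x)=\Omega_\nu(-x)\mathsf s$ on the components with $\beta\in\Sigma_M$, hence also after multiplication by $g_\beta$. By \eqref{eq:U},
\[
\partial_\nu^h\widetilde\cU=(\partial_\nu^{\gamma_0}+\Omega_\nu(x))\widetilde\cU+\log|x|\,(\Omega_\nu(-x)-\Omega_\nu(x))g_\beta\mathsf s\,\cU ,
\]
and the last term tends to $0$. Every term in \eqref{eq:j1}, as well as the right side of \eqref{eq:j2}, is killed by $\partial_\nu^h-\partial_\nu^{\gamma_0}-\Omega_\nu(0)$.

We argue by induction on $r(M)$. The row $M$ of $\Omega_\nu$ only involves components with smaller $r$. So if the claims hold for the component $M$ on a test function $\psi$, they hold on $\nu\cdot\psi$. The algebra generated by $\ker\beta$ and $p_2$ has $1,\eta$ as a basis of $S$ over it. Starting from the $\varphi$ and $\eta\cdot\varphi$, we therefore reach all test functions.
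\end{proof}

\section{The formula when $\gamma$ is generic}\label{sec:gen}

This section is devoted to the following result. By Proposition \ref{prop:Q} and the density of $C_c^\infty(\fh_i)^W$ in $\mathcal G^W$, it implies the first part of Theorem \ref{thm:main}.

\begin{theorem}\label{thm:gen}
If $\gamma=ke^a\in H$ is generic and $M\supset H$, then
\begin{equation}\label{eq:dens}
\cK_{M,b}(\gamma)=\sum_{V\in\mathcal V}d(V,M)\,\cJ_V(\gamma,b,y)\,dy|_{\fh_V}.
\end{equation}
There is $N$ such that, if $a$ is at distance at least $\epsilon>0$ from the walls,
\begin{equation}\label{eq:bound}
|\cJ_V(\gamma,b,y)|\le C_\epsilon\,\delta(k)^{-N}e^{N(|a|+|y|)} .
\end{equation}
\end{theorem}

Every $V\in\mathcal V$ has $d(V,M)\neq0$ for some $M$. Indeed, complete $V$ to $\fa\cap\fa_G^\perp$ by independent projections of roots, and let $\fa_M$ be their common kernel. So \eqref{eq:dens} also shows that $\cJ_V$ is independent of the choices.

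We prove the theorem by induction on $r=r(M)$, for all $H$ simultaneously. For $r=0$, it is \eqref{eq:KG}. From now on $r\ge1$. A \emph{density} will mean a measure $\sum d(V,M)j_V(y)dy|_{\fh_V}$, and a bound on it will mean a bound on the $j_V$. The constants $C,N$ may change from line to line.

In Subsections \ref{sub:ch} and \ref{sub:cr}, we show that $\cK_{M,b}$ changes by a locally bounded density when $a$ moves. In Subsection \ref{sub:nomass}, we deduce that it is itself such a density. We identify it in Subsection \ref{sub:id}.

\subsection{Motion between the walls}\label{sub:ch}
Consider the term of \eqref{eq:K} indexed by $\alpha$. By induction, $\cK_{M_\alpha}$ is carried by the $\fh_{V'}$ with $d(V',M_\alpha)\ne0$. For such $V'$, we have $\alpha^\vee\notin\fh_{V'}$, because $\alpha^\vee_M\neq0$ and $\alpha^\vee_{M_\alpha}=0$. Hence there is $C_0$ such that
\begin{equation}\label{eq:far}
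\text{the term }\alpha\text{ of \eqref{eq:K} vanishes on }\bB_R\text{ when }|\alpha(a)|\ge C_0R .
\end{equation}
This also holds for Levi subgroups with smaller $r$.

Integrate this term along a segment $a+\tau\nu$, $\tau\in I$, that meets no wall. Put $\fh_V=\fh_{V'}\oplus\R\alpha^\vee$. For $y'\in\fh_{V'}$, we have
\[
y=s_{\alpha,a+\tau\nu}y'=y'+\alpha(a+\tau\nu-y')\alpha^\vee .
\]
So $\alpha(a+\tau\nu)=\alpha(y+y')/2$, and $|\alpha(\nu)||\alpha_M^\vee|d(V',M_\alpha)\,d\tau\,dy'=d(V,M)\,dy$. The integral is thus the negative of the density whose contribution on $\fh_V$ is
\begin{equation}\label{eq:fold}
\mathbf 1_{\tau\in I}\,\sgn\alpha(\nu)\,c_\alpha(\gamma_\tau)\,\cJ_{V'}(\gamma_\tau,s_\alpha b,y').
\end{equation}
At distance $\ge\epsilon$ from the walls, $|c_\alpha|\le C_\epsilon/\delta(k)$. If moreover the segment has size $O(R)$, with $R\ge1$, then \eqref{eq:fold} is bounded on $\bB_R$ by $C_\epsilon\delta(k)^{-N}e^{NR}$.

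\subsection{The cancellation of the poles}\label{sub:cr}
We use the notation of Section \ref{sec:wall}, and let $R\ge1$. Take $a_0$ of size $O(R)$, such that $|\alpha(a_0)|\ge C_1R$ for every root $\alpha$ that does not vanish on the wall. Here $C_1$ is a large constant. Such points exist in every codimension one face of the arrangement of walls.

\begin{proposition}\label{prop:cross}
On $\bB_R$, the difference $\cK_{M,b}(1)-\cK_{M,b}(-1)$ is a density bounded by $C\delta(k)^{-N}e^{NR}$.
\end{proposition}
\begin{proof}
If $\beta\in\Sigma_M$, the roots that vanish on the wall lie in $\Sigma_M$. The difference is then $0$, by \eqref{eq:far} and Theorem \ref{thm:jump}.

Let $\beta\notin\Sigma_M$. For the same reason, on a ball whose radius is a large multiple of $R$, the distribution $\cK_{M_\beta}(x)$ does not depend on $x\in[-1,1]$. So it obeys the bound that holds at $x=1$.

On $\bB_R$, only the roots $\alpha$ that vanish on the wall contribute to \eqref{eq:K}, and they have $M_\alpha=M_\beta$. If $\alpha\neq\pm\beta$, then $\alpha$ is nonreal, and \eqref{eq:fold} has the required bound.

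Let $N_0$ be an integer for which \eqref{eq:bound} holds at the previous stage, and put $\chi(l)=(1-l^2/4)^{N_0}$. The coefficient $\pm c_{\pm\beta}$ of the remaining term differs from $\chi(2x)/x$ by a bounded function. This difference is again handled by \eqref{eq:fold}. We are left with a principal value integral, and with the jump \eqref{eq:j2}.

Write $y=y_0+t\eta$ with $\beta(y_0)=0$, and pair with a test function $\psi(y_0)$ supported in $\bB_R$. Let $\|\psi\|_{L^1}$ be the sum of its $L^1$ norms on the spaces $i\ft\oplus V'$, where $V'$ runs over the subspaces for $H^\beta$ with $d(V',M_\beta)\neq0$. The pairing turns $\cK_{M_\beta,b}(0)$ into a distribution $\sF_b(t)$.

By \eqref{eq:far} and the Cauchy--Riemann form of \eqref{eq:K} on $H^\beta$, the pairing turns $\cK'_{M_\beta,b}(\vartheta)$ into holomorphic functions $\sF_b^\pm(t+i\vartheta)$. They are defined for $0<\pm\vartheta\le2\vartheta_0=c\,\delta(k)$. By induction and \eqref{eq:delta},
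\begin{equation}\label{eq:poly}
|\sF_b^\pm(t+i\vartheta)|\le Ce^{CR}|\vartheta|^{-N_0}\|\psi\|_{L^1}.
\end{equation}
We denote their boundary values by $\sF_b^\pm(t)$. By \eqref{eq:j1},
\begin{equation}\label{eq:FF}
\sF_b^++\sF_b^-=2\pi\sigma\sF_b,\qquad\sF_{sb}(-t)=\sF_b(t).
\end{equation}

Up to the factor $|\beta_M^\vee|$, the principal value is $-\mathrm{p.v.}\int_{-1}^1\sF_{sb}(2x-t)\chi(2x)dx/x$. Adding the jump, we must bound
\[
\Theta(t)=\mathrm{p.v.}\int_{-2}^2\sF_b(t+l)\chi(l)\frac{dl}l-\frac i{2\sigma}\bigl(\sF_b^+(t)-\sF_{sb}^+(-t)\bigr).
\]
Let $\Gamma^\pm$ be the broken line from $-2$ to $2$ through $\pm i\vartheta_0$. By Cauchy's theorem,
\[
\mathrm{p.v.}\int_{-2}^2\sF_b^\pm(t+l)\chi(l)\frac{dl}l=\pm i\pi\sF_b^\pm(t)+\int_{\Gamma^\pm}\sF_b^\pm(t+l)\chi(l)\frac{dl}l .
\]
With \eqref{eq:FF}, this gives
\[
\Theta(t)=\frac i{2\sigma}\bigl(\sF^+_{sb}(-t)-\sF_b^-(t)\bigr)+\frac1{2\pi\sigma}\sum_\pm\int_{\Gamma^\pm}\sF_b^\pm(t+l)\chi(l)\frac{dl}l .
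\]

Define $\mathsf G(\zeta)$ as $\sF_{sb}^+(-\zeta)-\sF_b^-(\zeta)$ below the real axis, and as $\sF_b^+(\zeta)-\sF_{sb}^-(-\zeta)$ above it. By \eqref{eq:FF}, the two boundary values agree. So $\mathsf G$ is holomorphic across the axis, and the bracket in $\Theta$ equals
\[
\mathsf G(t)=\frac1{2\pi i}\int_{\Gamma^--\Gamma^+}\mathsf G(t+l)\chi(l)\frac{dl}l .
\]
On $\Gamma^\pm$, we have $|l|\ge\vartheta_0/2$ and $|\chi(l)|\le C\vartheta_0^{-N_0}|\mathrm{Im}\,l|^{N_0}$. By \eqref{eq:poly},
\[
|\Theta(t)|\le Ce^{CR}\vartheta_0^{-N_0-1}\|\psi\|_{L^1}.
\]
A bounded bilinear form on $L^1\times L^1$ has a bounded kernel. So we obtain a density, with the stated bound, on the spaces $i\ft\oplus V'\oplus\R\eta$.
\end{proof}

Two points of size $O(R)$, at distance $\ge\epsilon$ from the walls, can be joined by a bounded number of segments of the two kinds just considered. So on $\bB_R$, the corresponding $\cK_{M,b}$ differ by a density bounded by $C_\epsilon\delta(k)^{-N}e^{NR}$.

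Suppose that only imaginary roots vanish on $\nu\in\fa$. By \eqref{eq:far}, the restriction of $\cK_{M,b}(\gamma e^{\tau\nu})$ to $\bB_R$ is independent of $\tau\ge C_\nu(R+|a|)$. Letting $\tau\to\infty$ in \eqref{eq:supp}, we get
\begin{equation}\label{eq:half}
\cK_{M,b}(\gamma e^{\tau\nu})=0\ \text{ on }\bB_R\cap\{\langle\nu,y\rangle>0\},\qquad\tau\ge C_\nu(R+|a|).
\end{equation}
Finitely many such half-spaces cover $\fh_i\setminus i\ft$. Therefore
\begin{equation}\label{eq:dec}
\cK_{M,b}(\gamma)=\cK^{\mathrm{ac}}(\gamma)+\mathcal S(k),
\end{equation}
where $\cK^{\mathrm{ac}}$ is a density with the bound \eqref{eq:bound}, and $\mathcal S(k)$ is supported in $i\ft$. Since $r\ge1$, a density gives no mass to $i\ft$. So $\mathcal S(k)$ does not depend on $a$.

\subsection{The vanishing of $\mathcal S$}\label{sub:nomass}
We first sharpen \eqref{eq:supp}.

\begin{proposition}\label{prop:supp}
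If $\gamma$ is generic and $h\in\operatorname{supp}\cU_{M,b}(\gamma)$, there is $w\in W$ such that $\langle wh+a,a\rangle\le0$. Consequently, $|h|^2\ge|a|^2+|wh+a|^2$.
\end{proposition}
\begin{proof}
Let $O(a)$ be the $W$-invariant open set where all the $\langle wh+a,a\rangle$ are positive. If $h\in O(a)$ and $\tau\ge1$, then $h-(\tau-1)a\in O(\tau a)$. By \eqref{eq:K} and induction on $r(M)$, the restriction of $\cK_{M,b}(ke^{\tau a})$ to $a+O(a)$ does not depend on $\tau\ge1$. On this set $\langle y,a\rangle>0$. So the restriction vanishes, by \eqref{eq:supp} with $\tau\to\infty$.
\end{proof}

\begin{proposition}
We have $\mathcal S(k)=0$.
\end{proposition}
\begin{proof}
Write $y=Y+y_\fa$. On a ball $\bB_R$, and for $k$ in a small connected open set, we have a finite sum
\[
\mathcal S(k)=\sum_\mu\mathcal S_\mu(k,Y)\,\partial^\mu\delta_0(y_\fa).
\]
Take $a$ so far from the root hyperplanes that \eqref{eq:far} applies to all $\alpha\notin\Sigma_M$. Pair \eqref{eq:dec} in $y_\fa$ with $y_\fa^\mu\chi(y_\fa/\epsilon)$, where $\chi$ is a cutoff equal to $1$ near $0$. The result is holomorphic in $ke^Y$, and it differs from $(-1)^{|\mu|}\mu!\,\mathcal S_\mu$ by $O(\epsilon)$, uniformly. So the $\mathcal S_\mu$ are holomorphic in $ke^Y$.

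Suppose that they do not all vanish, and let $m$ be the largest $|\mu|$ that occurs. We can then choose $k$, and a small $a\ne0$ off the walls, such that $\sum_{|\mu|=m}\mathcal S_\mu(k,0)a^\mu\ne0$. Put
\[
\varphi_t(h)=(2\pi t)^{-\dim\fh/2}e^{-|h|^2/2t},\qquad\varpi_t=t^{-\dim\fa/2}e^{-|a|^2/2t}.
\]
Let $\chi$ now be a radial cutoff, equal to $1$ on $\bB_{2|a|}$ and supported in $\bB_{3|a|}$. We pair \eqref{eq:dec} with $(\chi\varphi_t)(y-a)$, and let $t\to0$.

The contribution of $\mathcal S$ is asymptotic to a nonzero multiple of $t^{-m}\varpi_t$. The bounded density $\cK^{\mathrm{ac}}$ lives in dimension $\dim\ft+r$, so by Proposition \ref{prop:supp} it contributes $O(t^{r/2}\varpi_t)$. By Proposition \ref{prop:Q}, removing $\chi$ changes $u_M$ by $O(e^{-|a|^2/t})$. We will therefore have a contradiction if we show that
\begin{equation}\label{eq:heat}
u_M(\gamma,\varphi_t)=o(\varpi_t).
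\end{equation}

Up to a factor tending to $1$, we have $Q_{\varphi_t}=\exp(-tC^{\fg,X}/2)$. The Casimir differs from the Bochner Laplacian by a parallel endomorphism. By Kato's inequality, for $t\le1$ the kernel is thus dominated by a multiple of the scalar heat kernel $p_t$. By Proposition \ref{prop:base} with trivial $E$, the unweighted orbital integral of $p_t$ is $O(\varpi_t)$.

Since $M\ne G$, the weight $v_M$ vanishes on the flat $H^0x_0$. So it is at most $\epsilon$ on a tubular neighborhood of this flat, and that neighborhood contributes $O(\epsilon\varpi_t)$. Outside it, convexity gives $d(x,\gamma x)\ge|a|+c\,d(x,H^0x_0)$ with $c>0$. In nonpositive curvature, $p_t\le(2\pi t)^{-\dim X/2}e^{-d^2/2t}$. So the remaining contribution is exponentially smaller than $\varpi_t$. This proves \eqref{eq:heat}.
\end{proof}

\subsection{Identification of the density}\label{sub:id}
We now know that $\cK_{M,b}(\gamma)$ is a density with the bound \eqref{eq:bound}. It is enough to compute it outside finitely many affine subspaces of dimension less than $\dim\ft+r$.

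Let $\nu$ be admissible, and work in the half-space $\langle\nu,y\rangle>0$. By \eqref{eq:half}, the distribution $-\cK_{M,b}(\gamma)$ is the integral of \eqref{eq:K} along $\gamma_\tau$, $\tau>0$, plus the sum of the jumps. The integral is a principal value at each crossing time $\tau_0$.

Away from the subspaces $s_{\alpha,a+\tau_0\nu}\fh_{V'}$, the integrand vanishes for $\tau$ near $\tau_0$. So \eqref{eq:fold} applies with $I=(0,\infty)$. This gives the first sum in \eqref{eq:rec}.

By \eqref{eq:j2}, the negative of the jump at the wall of $\pm\beta\notin\Sigma_M$ is
\[
i\,\sgn\beta(\nu)\,\frac{|\beta_M^\vee|}{2\sigma}\bigl(\cK'_{M_\beta,b}(+0)-s_*\cK'_{M_\beta,sb}(+0)\bigr).
\]
By induction and \eqref{eq:form}, outside finitely many subspaces of lower dimension, $\cK'(+0)$ is given by the pointwise limits in \eqref{eq:rec}. If $V=V'\oplus\R\beta^\vee$ with $V'\subset\ker\beta$, then
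\[
d(V,M)=\frac{|\beta_M^\vee|}{2\sigma}\,d(V',M_\beta).
\]
Since $\mathbf c_{-\beta}=\mathbf c_\beta s$, we get the terms $\pm\beta$ of the second sum in \eqref{eq:rec}. This proves Theorem \ref{thm:gen}. \qed

\section{The formula for arbitrary semisimple elements}\label{sec:fin}

We now prove the second part of Theorem \ref{thm:main}, and we use its notation. We first show that the limit exists, and then identify it by Harish-Chandra's limit formula.

\subsection{Existence of the limit}
The space $\fa_M$ is central in $\fz(\gamma)$, so $H\subset M$. Since $\fh$ is fundamental in $\fz(\gamma)$, no real root has $\xi_\beta(\gamma)=1$. Hence $\gamma_\epsilon=\gamma e^{\epsilon Y_0}$ is generic for small $\epsilon>0$, and $\delta(ke^{\epsilon Y_0})\ge c\epsilon$. By Theorem \ref{thm:gen},
\[
|\langle\cU(\gamma_\epsilon),\psi\rangle|\le C\epsilon^{-N}\|\psi\|_{N+1}.
\]

The components $M'\supset M$ of \eqref{eq:U} form a closed system. Its coefficients are smooth at $\gamma$, because $\xi_\alpha(\gamma)\ne1$ for $\alpha\notin\Sigma_M$. We integrate this system in the direction $Y_0$. Each integration gains a power of $\epsilon$ and costs one derivative of $\psi$. After finitely many steps, we find that $\cU_{M'}(\gamma_\epsilon)$ converges to a functional that is continuous for some norm $\|\cdot\|_{N'}$.

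So the limit in \eqref{eq:main2} exists, and it is continuous in $\varphi\in\mathcal G^W$. By Proposition \ref{prop:Q}, we may assume that $\varphi$ has compact support. Since $\cD_b(q)-q(\partial)$ has order less than $\deg q$, we also see that all derivatives of the $u_{M'}$ remain bounded at $\gamma_\epsilon$.

\subsection{Identification of the limit}
By Theorem \ref{thm:gen}, the sum in \eqref{eq:main2} is $(\cD_b(\pi_\gamma)u)_M(\gamma_\epsilon)$.

Let $W_\gamma$ be the Weyl group of $\fz(\gamma)_\C$, acting in the chart $Y\mapsto\gamma e^Y$, $Y\in\fh_\C$. It fixes $\fa_M$, and $\xi_{w\alpha}(\gamma)=\xi_\alpha(\gamma)$ for $w\in W_\gamma$. By induction from \eqref{eq:D}, such a $w$ carries the row $M$ of $\cD_b(q)$ to that of $\cD_{wb}(wq)$. The same induction shows that this row depends on $b$ only through $b\setminus\Sigma_M$. By our choice of $b$, this set is stable under $W_\gamma$.

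Thus the row $M$ of $\cD_b(\pi_\gamma)-\pi_\gamma(\partial)$, with its coefficients evaluated at $\gamma$, consists of $W_\gamma$-antisymmetric polynomials in $\partial$. Their degree is less than $\deg\pi_\gamma$, so they vanish. Since the derivatives of the $u_{M'}$ are bounded, the right side of \eqref{eq:main2} equals
\[
\kappa_\gamma\lim_{\epsilon\to0^+}\pi_\gamma(\partial)u_M(\gamma_\epsilon).
\]

For $M=G$, this is $D(\gamma)\Tr_G^{[\gamma]}[Q_\varphi]$ by Harish-Chandra's limit formula \cite[Lemma 28]{HC}, with the constant determined in the proof of \cite[Theorem 9.1]{BS}. That formula is obtained by descent. One integrates first over $H^0\backslash Z^0(\gamma)$ and applies the limit formula of $Z^0(\gamma)$. One then integrates over a compact subset of $Z^0(\gamma)\backslash G$. The weight $v_M$ is left $Z^0(\gamma)$-invariant, so it enters only the last integration. Hence the formula holds for $M$ with the same constant. This proves Theorem \ref{thm:main}. \qed

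\section{Two examples}\label{sec:ex}

We end by writing out \eqref{eq:rec} for split Cartan subgroups in rank one and rank two. In both cases $M=H$ and $k=1$, so that only $V=\fa$ contributes.

\subsection{The group $\mathrm{SL}_2(\R)$}
Let $b=\{\beta\}$, let $\gamma=e^{x\beta^\vee/2}$ with $x>0$, and let $E$ be the character of weight $n$. If $y=t\beta^\vee/2$, then \eqref{eq:rec} gives
\[
\cJ_\fa=\frac{\mathbf 1_{t>2x}}{e^{t/2}-1}+\mathbf 1_{t<0}\left(\frac{\cosh(nt/2)}{\sinh(t/2)}-\frac1{e^{t/2}-1}\right).
\]
The two poles at $t=0$ cancel. So $D(\gamma)\Tr_M^{[\gamma]}[Q_\varphi]$ equals
\[
\frac{|\beta^\vee|}2\int_x^\infty\varphi\Bigl(\frac{l\beta^\vee}2\Bigr)\left[\frac12\coth\frac{l+x}4+\frac12\coth\frac{l-x}4-\frac{\cosh(n(l-x)/2)}{\sinh((l-x)/2)}\right]dl .
\]
For $n=0$, the bracket is $\cosh(l/2)/(\sinh(l/2)+\sinh(x/2))$. This is also what one finds directly by inverting the Abel transform.

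\subsection{The group $\mathrm{SL}_3(\R)$}
Let $E$ be trivial, and let $b$ be the standard positive system. Take $y=\mathrm{diag}(y_1,y_2,y_3)$ with $y_2,y_3>0$, and take $a$ dominant and far from the walls relative to $|y|$. Put $X_j=e^{y_j}$. We can choose $\nu$ so that the ray crosses only the wall $a_1=a_2$. The two sums in \eqref{eq:rec} are then
\[
-\frac1{X_1X_2+1}\left(\frac1{X_1-1}+\frac1{X_2^{-1}-1}\right)\quad\text{and}\quad\frac{2(X_2-X_1)}{(X_1^2-1)(X_2^2-1)} .
\]
Each has poles on the boundary of this region. Their sum is
\[
\cJ_\fa=\frac1{X_1X_2+1}\left(\frac1{X_1+1}+\frac{X_2}{X_2+1}\right),
\]
which is bounded, in agreement with Theorem \ref{thm:gen}.

\end{document}
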